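# Maximal KAM tori with polynomially decaying actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuksin and Bourgain asked whether a nearly integrable Hamiltonian PDE can have full-dimensional invariant tori whose actions decay only like a power of the mode number. We construct such tori for the Kirchhoff string equation, which is quasi-linear and has no external parameters. We also construct them for the nonlinear Schrödinger equation with a convolution potential.

## 1. Introduction

Call an invariant torus *maximal, with profile* $(a_j)$, if it has one angle for every Fourier mode and the $j$-th linear action is comparable to $a_j>0$ at each of its points. Kuksin [K, Problem 7.1] and Bourgain [B1, §3] raised the problem of such tori with $a_j\asymp j^{-M}$.

**Previous results.** Outside completely integrable equations, the best results I know are the following.

* For NLS with a convolution potential, which supplies infinitely many external parameters, Bourgain [B2] obtained the profile $e^{-c\sqrt{|j|}}$. This was extended to $e^{-c|j|^\theta}$ in [CLSY, BMP1]. The slowest known decay is Cong's $\exp(-c\log^\sigma|j|)$, $\sigma>2$ [C]. The tori of finite regularity in [BMP2] have a sparse set of angles.
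* Without external parameters, Bernier, Grébert and Robert [BGR] found lacunary infinite-dimensional tori for NLS; see [WY, H] for other equations. Bernier and Procesi [BP] obtained full-dimensional tori with super-exponentially decaying amplitudes. They point out that maximal tori are known only with external parameters.
* Tong and Li [TL] showed that tori with a polynomial profile can fail to persist for NLS, even under a Diophantine condition of Bourgain's type.
* For the Kirchhoff equation, there are quasi-periodic solutions under external forcing [M], and long-time stability results without forcing [LX].

**New results.** Consider
$$u_{tt}=m\Big(\int_0^\pi u_x^2\,dx\Big)u_{xx},\qquad u(t,0)=u(t,\pi)=0,\tag{K}$$
where $m$ is real analytic near $0$, $m(0)=1$ and $m'(0)\ne0$. Kirchhoff's string is $m(s)=1+s$. Write $u=\sqrt{2/\pi}\sum_{j\ge1}q_j\sin jx$ and $E_j=j^2q_j^2+(dq_j/dt)^2$. Infinite tori carry the product topology.

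**Theorem A.** *There are $\varepsilon_0,C>0$ with the following property. Let $0<\varepsilon\le\varepsilon_0$, and let $(a_j)$ be any sequence with $0<a_j\le\varepsilon j^{-10^6}$. Then there are rationally independent frequencies $(\Omega_j)_{j\geq1}$ and a continuous injection $\mathcal U:\mathbb T^{\mathbb N}\to H^1_0\times L^2$ such that:*

1. *for every $\theta$, $(u,u_t)=\mathcal U(\theta+\Omega t)$ is a global classical solution of (K);*
2. *on the image of $\mathcal U$, $\ |E_j/a_j-1|\le C\varepsilon^{1/800}$ for all $j$.*

The choice $a_j=\varepsilon j^{-M}$, $M\ge10^6$, answers the question of Kuksin and Bourgain affirmatively for a fixed equation. These solutions are almost periodic, are not quasi-periodic, and have finite Sobolev regularity.

The same iteration applies to Bourgain's model
$$-iu_t=-u_{xx}+V*u+f(|u|^2)u,\qquad u=\sum_{j\in\mathbb Z}u_je^{ijx},\tag{S}$$
where $V*e^{ijx}=V_je^{ijx}$, $f$ is real analytic near $0$, and $f(0)=0$. Put $\langle j\rangle=\max(1,|j|)$.

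**Theorem B.** *Let $M\ge400$, let $\varepsilon>0$ be small in terms of $f$ and $M$, and put $a_j=\varepsilon\langle j\rangle^{-M}$. For every $V^0\in[-1,1]^{\mathbb Z}$ there is a real $V$ with $\|V-V^0\|_\infty\le\varepsilon^{1/3}$ such that (S) has an embedded invariant torus $\mathbb T^{\mathbb Z}\hookrightarrow H^1$. The flow on it is linear with rationally independent frequencies, and $\big||u_j|^2/a_j-1\big|\le C\varepsilon^{1/20}$ for all $j$.*

The exponents are not optimized. Both theorems are existence statements without measure estimates. I do not treat NLS without a potential.

**Method.** The quasi-linearity of (K) is handled with the idea of Feola and Procesi [FP]. They apply the transformations that straighten the top-order term, including a reparametrization of time, to the nonlinear vector field itself rather than only to its linearization. They work in a reversible class that is stable under these transformations, and update the transformations at each Newton step, so that the losses of analyticity are summable. Here physical time becomes a dependent variable, which is corrected at every step. Related transformations of (K) appear in [M, BH].

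Polynomial decay needs a second ingredient. We do not require a lower bound on all divisors. We measure the harmonics of the perturbation in $\ell^p$ with $p=1/50$, which is a convolution algebra. At each step we move the actions randomly, so that each dangerous harmonic is resonant with probability at most $q$. For some choice, the resonant harmonics then have relative size $O(q^{1/p})$, and we leave them in the perturbation. This estimate does not depend on the number of modes.

The use of fractional powers is inspired by Aizenman and Molchanov [AM]; fractional moments are also applied to a single homological equation in [TL]. The use of Cartesian variables together with actions follows [B2]. The preliminary removal of strongly nonresonant terms is in the spirit of [Ko, BGR].

Constants $C$ depend only on $m$, or on $f$ and $M$.

## 2. Preparation of the Kirchhoff equation

### 2.1. Straightening the top-order term

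Put $\nu=m'(0)/8$. Let $g$ be the analytic solution of $g(Q)^4=m(Q/g(Q)^2)$ with $g(0)=1$, so that $g'(0)=2\nu$. For a complex sequence $z$ with $\sum l^2|z_l|^2$ small, set
$$Q=\tfrac14\sum(z_l+\bar z_l)^2,\qquad Q_1=\sum l(z_l^2-\bar z_l^2),\qquad Q_2=\sum l^2(z_l^2+\bar z_l^2),$$
$$U=\frac{g'(Q)Q_2+\frac14g''(Q)Q_1^2}{2\,(g(Q)-2Qg'(Q))}\in\mathbb R .$$
With a dot denoting $d/d\tau$, consider
$$\dot z_j=ijz_j+\frac ij\,U\,(z_j+\bar z_j),\qquad \dot t=g(Q)^{-2}.\tag{1}$$

Solutions of (1) give solutions of (K), by a Liouville transformation. Indeed, $x_j=\operatorname{Re}z_j/j$ satisfies $\dot x_j=-\operatorname{Im}z_j$ and $\ddot x_j=-j^2x_j-2Ux_j$. Also $Q=\sum l^2x_l^2$, $\dot Q=iQ_1/2$ and $\ddot Q=-Q_2-4UQ$. Hence $g=g(Q)$ satisfies $\ddot g=-2Ug$. For $q_j=x_j/g$ we get
$$\frac{dq_j}{dt}=g\dot x_j-\dot gx_j,\qquad \frac{d^2q_j}{dt^2}=-j^2g^4q_j=-j^2m\Big(\sum l^2q_l^2\Big)q_j.\tag{2}$$
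The map $z\mapsto(u,u_t)$ is injective, because $(u,u_t)$ determines $g$ and $dg/dt$.

### 2.2. Removing strongly nonresonant terms

We use power series with real coefficients in independent variables $I_l,Z_l,\bar Z_l$. They will be evaluated at $|w_l|^2,w_l^2,\bar w_l^2$. A bar on a series exchanges $Z$ and $\bar Z$, and $\ll$ denotes coefficientwise domination. Let
$$L=\sum_l(I_l+l^2Z_l+l^2\bar Z_l).$$
Fix a small $R>0$. The norm of a family $(F_j)$ is $\sum b_dR^d$, where the $b_d$ are the least constants with $F_j\ll\sum b_dL^d$ for all $j$. This is a Banach algebra norm.

Call a monomial *$j$-low* if it has degree at most $j^{1/4}$ and contains no $Z_l$ or $\bar Z_l$ with $l>j^{3/4}/2$. Let $\Pi_j$ be the projection onto these monomials.

**Lemma 1.** *There are series $c_j,A_j,B_j$ and $A_0=\bar A_0$, without constant terms, such that $z_j=w_j+c_j\bar w_j$ maps small solutions of*
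$$\dot w_j=i(j+A_j)w_j+iB_j\bar w_j,\qquad \dot t=1+A_0\tag{3}$$
*to solutions of (1). The families $(j^2c_j),(jA_j),(jB_j)$ and $A_0$ have finite norm, and $\Pi_jB_j=0$. The linear parts of $A_j$, $B_j$ and $A_0$ are respectively*
$$\frac\nu j\sum_l l^2(Z_l+\bar Z_l),\qquad \frac\nu j\sum_{l>j^{3/4}/2} l^2(Z_l+\bar Z_l),\qquad -\nu\sum_l(2I_l+Z_l+\bar Z_l).$$

*Proof.* Under the substitution,
$$z_l^2=Z_l+2c_lI_l+c_l^2\bar Z_l,\qquad |z_l|^2=(1+c_l\bar c_l)I_l+\bar c_lZ_l+c_l\bar Z_l.$$
So, for $(l^2c_l)$ in the unit ball, $U$ and $A_0:=g^{-2}-1$ have norm at most $CR$ and are $CR$-Lipschitz in $(l^2c_l)$.

Along (3), $d/d\tau=i(\Lambda+\mathcal D)$, where $\Lambda=\sum 2l(Z_l\partial_{Z_l}-\bar Z_l\partial_{\bar Z_l})$ and
$$\mathcal D=\sum_l\Big[2(A_lZ_l+B_lI_l)\partial_{Z_l}-2(\bar A_l\bar Z_l+\bar B_lI_l)\partial_{\bar Z_l}+\big((A_l-\bar A_l)I_l+B_l\bar Z_l-\bar B_lZ_l\big)\partial_{I_l}\Big].$$
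Comparing the coefficients of $w_j$ and $\bar w_j$ in (1), it suffices to solve
$$A_j=\frac Uj(1+\bar c_j)+c_j\bar B_j,\qquad B_j+(\Lambda-2j)c_j=F_j:=\frac Uj(1+c_j)+c_j\bar A_j-\mathcal Dc_j .$$
We split the second equation as $B_j=(1-\Pi_j)F_j$ and $c_j=(\Lambda-2j)^{-1}\Pi_jF_j$. On $j$-low monomials, $|\Lambda-2j|\ge j$.

Suppose that $c_j=\Pi_jc_j\ll j^{-2}\phi(L)$ and $lA_l,lB_l\ll\psi(L)$. Differentiating $c_j$ produces a degree factor of at most $j^{1/4}$, and only $l\le j^{3/4}$ contribute through $\partial_{Z_l},\partial_{\bar Z_l}$. The formula for $\mathcal D$ therefore gives
$$\mathcal Dc_j\ll 6j^{1/4}j^{3/4}j^{-2}\phi(L)\psi(L).$$
Thus $(j\mathcal Dc_j)$ is a bounded bilinear function of the unknowns $(j^2c_j,jA_j,jB_j)$. For small $R$, the equations define a contraction on a ball of radius $CR$. The linear parts follow from $U=\nu Q_2+\dots$ and $g^{-2}=1-4\nu Q+\dots$ ∎

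## 3. Vector fields with $\ell^p$ harmonics

### 3.1. Definitions

Put $p=1/50$ and $\mu_j=j^{-600}$. A *domain* is a triple $\mathfrak d=(\xi,\rho,\sigma)$ with $\xi_j\ge0$, $\rho>0$ and $0\le\sigma\le1$. It determines
$$D=\{I\in\mathbb C^{\mathbb N}:\ \sup_j|I_j-\xi_j|/\mu_j<\rho\},\qquad r_j=e^\sigma(\xi_j+\rho\mu_j)^{1/2}.$$
For $0<\Delta\le\sigma$, let $\mathfrak d-\Delta=(\xi,e^{-\Delta}\rho,\sigma-\Delta)$.

A *coefficient* is a function $f$ on $D$ that is, on each smaller concentric polydisc, a uniform limit of polynomials in finitely many variables. Write $\partial_l=\partial/\partial I_l$. Cauchy's inequality in the direction $(\rho\mu_le^{i\phi_l})_l$, with suitable phases, gives
$$\sum_l\rho\mu_l|\partial_lf|\le C\Delta^{-1}\sup_D|f|\quad\text{on the polydisc of }\mathfrak d-\Delta.\tag{4}$$

Write $w_j^+=w_j$, $w_j^-=\bar w_j$ and $I_j=w_j^+w_j^-$. Integer vectors are always finitely supported, and $e_j$ are the basis vectors. A function of *charge* $\alpha$ is
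$$F=f(I)w^{[\alpha]},\qquad w^{[\alpha]}=\prod_{\alpha_j\neq0}\big(w_j^{\operatorname{sign}\alpha_j}\big)^{|\alpha_j|},\qquad\text{with norm}\quad |F|=\sup_D|f|\prod_j r_j^{|\alpha_j|}.$$
Charges add under multiplication, and $|FF'|\le|F||F'|$ because $|I_j|\le r_j^2$. We set $\partial_lF=(\partial_lf)w^{[\alpha]}$.

A vector field $X$, viewed as a derivation, has *harmonic* $k$ if $Xw_j^\pm$ has charge $k\pm e_j$ and $Xt$ has charge $k$. No component depends on $t$. Harmonics add under brackets. Until Section 7, all harmonics have even entries. Define
$$|X|_0=|Xt|,\qquad |X|_j=\max\Big(\frac{j|Xw_j^\pm|}{r_j},\frac{|XI_j|}{\rho\mu_j}\Big),\qquad |X|=\sup_{j\ge0}|X|_j .$$

To control the twist we need a seminorm. If $k_l=0$, let $\partial_lX$ be the field with components $\partial_l(Xw_j^\pm)$ and $\partial_l(Xt)$. Put
$$[X]=\rho\sup_{l:\,k_l=0}\ \max\Big(\sup_{j\ne l}|\partial_lX|_j,\ \frac{|\partial_l(Xw_l^\pm)|}{l\,r_l}\Big).$$
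Finally let $\chi(k)=\max\{j^{300}:k_j\ne0\}$, with $\chi(0)=1$. For a sum $X=\sum_kX_k$ over harmonics, set
$$|X_k|_*=\chi(k)|X_k|+[X_k],\qquad \|X\|=\Big(\sum_k|X_k|_*^p\Big)^{1/p}.$$
Then $\|\cdot\|^p$ is subadditive and $\sum_k|X_k|_*\le\|X\|$.

### 3.2. Estimates

**Lemma 2.** *Let $X$ have harmonic $k$. Let primes refer to a domain $(\xi',\rho',\sigma')$ with $\sigma'\le\sigma$ and $|\xi_j'-\xi_j|+\rho'\mu_j\le\rho\mu_j$ for all $j$. Then $|X|_*'\le(\rho/\rho')|X|_*$.*

*If moreover $r_j'\le\vartheta r_j$, with $\vartheta\le1$, on a set of indices over which $\sum|k_j|\ge6$, then*
$$|X|'_*\le\max(\vartheta^4,\vartheta^6\rho/\rho')\,|X|_*.$$

*Proof.* We have $D'\subset D$ and $r_j'\le r_j$. The monomial $w^{[k\pm e_j]}$ has odd degree in mode $j$. So division by $r_j$ leaves only nonnegative powers of the radii, of total degree at least $4$ on the given set. The components $XI_j$ and $Xt$ have degree at least $6$ there, and the normalization of $XI_j$ costs $\rho/\rho'$. The same argument applies to $\partial_lX$. ∎

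**Lemma 3.** *Let primes refer to $\mathfrak d-\Delta$. For $X$ with one harmonic and $F$ with one charge,*
$$|XF|'\le C\Delta^{-1}|X||F|.\tag{5}$$
*For arbitrary fields $X,Y$ and $b\ge1$,*
$$\|\operatorname{ad}_X^bY\|'\le b!\,(C\Delta^{-2}\|X\|)^b\,\|Y\|.\tag{6}$$

*Proof.* We have
$$X(fw^{[\alpha]})=w^{[\alpha]}\sum_j\partial_jf\,XI_j+f\,Xw^{[\alpha]}.$$
The first term is bounded by (4). The second is bounded by $|\alpha|_1e^{-\Delta(|\alpha|_1-1)}|X||F|$. This proves (5).

Let $X,Y$ have harmonics $k,k'$, and let $W=\operatorname{ad}_XY$. Apply (5) to $W\varphi=X(Y\varphi)-Y(X\varphi)$ for $\varphi=w_j^\pm,I_j,t$. This gives
$$|W|'\le C\Delta^{-1}|X||Y|.\tag{7}$$
We claim that also
$$[W]'\le C\Delta^{-1}\big(|X|[Y]+[X]|Y|\big)+C\Delta^{-2}\chi(k)\chi(k')|X||Y|.\tag{8}$$
Fix $l$ with $k_l+k_l'=0$.

If $k_l\ne0$, then $\mu_l^{-1}\le\chi(k)\chi(k')$. Use (7) with $\Delta/2$, and then Cauchy's inequality in $I_l$. The result is bounded by the last term of (8).

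If $k_l=k_l'=0$, write $Xw_l^\pm=x^\pm w_l^\pm$. Let $X^{(l)}$ be $\partial_lX$ with its $w_l^\pm$ components deleted. For $F$ of charge $\alpha$, Leibniz's rule gives
$$\partial_l(XF)=X(\partial_lF)+X^{(l)}F+\partial_l(XI_l)\,\partial_lF+|\alpha_l|\,(\partial_lx^{\operatorname{sign}\alpha_l})F .$$
Here
$$\rho|X^{(l)}|\le[X],\qquad |\partial_l(XI_l)|'\le C\Delta^{-1}|X|,\qquad \rho|\partial_lx^\pm|\le l[X].$$
Take $F=Y\varphi$ with $\varphi\ne I_l$. By (5), the first three terms contribute at most $C\Delta^{-1}(|X|[Y]+[X]|Y|)$ to $[W]'$. The last term occurs only for $\varphi=w_l^\pm$, where the seminorm has weight $1/(lr_l)$. It contributes at most $C[X]|Y|$. Exchanging $X$ and $Y$ completes the proof of (8).

Since $\chi(k+k')\le\chi(k)\chi(k')$, the norm $\chi(k)|X|+\Delta[X]$ satisfies a bracket inequality with constant $C/\Delta$. Apply it $b$ times with $\Delta/b$ in place of $\Delta$. For an iterated bracket of single harmonics, measured in $|\cdot|_*$, this gives the constant
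$$(b/\Delta)(Cb/\Delta)^b\le b!\,(C'\Delta^{-2})^b.$$
Taking $p$-th powers and summing over the harmonics proves (6). ∎

### 3.3. Reversibility and Lie transforms

A field is *real* if it commutes with complex conjugation. A real field is *reversible* if it changes sign under $(w,\bar w,t)\mapsto(\bar w,w,-t)$, and *symmetric* if it is invariant. The field (3) is reversible. The bracket of a symmetric field with a reversible one is reversible.

A reversible field of harmonic $0$ is a *normal form*:
$$Nw_j^\pm=\pm i\omega_j(I)w_j^\pm,\qquad Nt=\omega_0(I),$$
with $\omega$ real for real $I$. If $\omega$ is constant, then $\operatorname{ad}_NY_k=i(k\cdot\omega)Y_k$, where $k\cdot\omega=\sum_{j\ge1}k_j\omega_j$.

Let $X=N+P$ be reversible, with $|\omega_j|\le C\chi(e_j)$. Let $G$ be symmetric, with $\Delta^{-2}\|G\|$ small and $\|\operatorname{ad}_GN\|<\infty$. By (6), on $\mathfrak d-\Delta$,
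$$X_+:=e^{\operatorname{ad}_G}X=N+P+\operatorname{ad}_GN+O\big(\Delta^{-2}\|G\|(\|P\|+\|\operatorname{ad}_GN\|)\big),\tag{9}$$
and $X_+$ is reversible.

For a function $F=\sum F_\alpha$, put $\|F\|=\sum\chi(\alpha)|F_\alpha|$. Iterating (5) gives
$$\|e^GF-F\|'\le C\Delta^{-1}\|G\|\|F\|.\tag{10}$$

The field $G$ is bounded and analytic for the norm $\sup|w_j|/r_j$. At real points, $|GI_j|\le\|G\|\rho\mu_j$. Also $|Gw_j|\le\|G\||w_j|$ pointwise, because $Gw_j$ is odd in mode $j$. So the time-one flow $\Phi$ of $G$ maps the real points of $\mathfrak d-\Delta$ into those of $\mathfrak d$. Taylor's formula gives $e^GF=F\circ\Phi$. Moreover,
$$|\Phi_j(w)-w_j|\le C\|G\||w_j|,\qquad X_+(F\circ\Phi)=(XF)\circ\Phi .\tag{11}$$
The last identity follows by summing $G^b(XF)=\sum_c\binom bc(\operatorname{ad}_G^cX)(G^{b-c}F)$. The sums converge absolutely by (5), (6) and $|\alpha\cdot\omega|\le C|\alpha|_1\chi(\alpha)$. The identity also holds for $F=t$, and $\|e^Gt-t\|'\le C\|G\|$.

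## 4. The initial step

Let $X$ be the field (3), on the domain $(a,e^{1/2}\varepsilon,1)$. There $r_j^2\le C\varepsilon\mu_j$. Let $X^{(d)}$ collect the terms of degree $d\ge1$ in $A_j,B_j,A_0$.

**Lemma 4.** $\|X^{(d)}\|\le(C\varepsilon)^d$.

*Proof.* Expand the degree-$d$ parts of $jA_j$, $jB_j$ and $A_0$ over ordered products $\zeta=Z_{l_1}^\pm\cdots Z_{l_b}^\pm$ with $b\le d$, where $Z^+=Z$ and $Z^-=\bar Z$. Put $H=l_1\cdots l_b$. By Lemma 1, the coefficient $f(I)$ of $\zeta$ satisfies $f\ll C^dH^2(\sum I_l)^{d-b}$. Hence
$$|f\zeta|\le(C\varepsilon)^dH^{-598},\qquad \varepsilon|\partial_l(f\zeta)|\le(C\varepsilon)^dH^{-298}.$$
In the second bound, $\partial_l$ hits either $f$ or a power of $I_l$ created by pairs $Z_l\bar Z_l$. The latter costs $Cd\,l^{600}\le Cd\,H^{300}$.

We sort the terms of the $w_j$ and $t$ components into three groups. The $\bar w_j$ components are treated in the same way.

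*(i) Terms of $A_j$ and $A_0$.* For a fixed $\zeta$, the terms for all $j$ together form a field with one harmonic $k$, and $\chi(k)\le H^{300}$. Its norm $|\cdot|_*$ is at most $(C\varepsilon)^dH^{-298}$.

*(ii) Terms of $B_j$ containing $Z_j$.* Use $Z_j\bar w_j=I_jw_j$ to remove one $Z_j$ from $\zeta$. We obtain terms of type (i) and degree $d-1$, with the factor $1/j$ replaced by $jI_j$. Now $j|jI_j|\le C\varepsilon$ and $\varepsilon\,\partial_j(jI_j)/j=\varepsilon$. So the bound in (i) holds, with $H$ computed from the shortened product.

*(iii) The other terms of $B_j$.* These have $k_j\ne0$, so only derivatives $\partial_l$ with $l\ne j$ enter the seminorm. They are not $j$-low, so $j\le Cd^4H^{4/3}$ and $\chi(k)\le C^dH^{400}$. For each $\zeta$ there are therefore at most $Cd^4H^{4/3}$ such terms, each of norm at most $(C\varepsilon)^dH^{-198}$.

Since $\frac43-198p<-1$, we have $\sum_\zeta H^{4/3-198p}\le C^d$. Summing $p$-th powers proves the lemma. ∎

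We shall use twice the following elementary fact:
$$k\ne0\text{ even},\ |k|_1\le4\quad\Longrightarrow\quad\Big|\sum jk_j\Big|\ge2.\tag{12}$$
It applies to all nonzero harmonics of $X^{(1)}$. Use (9) with $\Delta=1/2$ and
$$G_{-1}=\sum_{k\ne0}\frac{X_k^{(1)}}{i\sum jk_j},\qquad \|G_{-1}\|\le C\varepsilon.$$
On $(a,\varepsilon,1/2)$ we obtain a reversible field $X_0=N_0+P_0$ with $\|P_0\|\le C\varepsilon^2$. By Lemma 1, the frequencies of $N_0$ are
$$\omega_j=j+\nu jI_j,\qquad \omega_0=1-2\nu\sum I_l.$$

## 5. The iteration

Put
$$\rho_n=\varepsilon^{(21/20)^n},\qquad\eta_n=\rho_n^{1/200},\qquad\sigma_n=2^{-n-1},\qquad\gamma_n=\sum_{i<n}\rho_i^{1/4}.$$
Then $\rho_{n+1}=\rho_n\eta_n^{10}$. We write $C_n$ for quantities bounded by $C^{n+1}$. For small $\varepsilon$, we have $C_n\eta_n\le1$ for all $n$.

The actions that move at step $n$ are those in
$$T_n=\{j:\ a_j>\rho_n\eta_n^8\mu_j\}.$$
These finite sets increase to $\mathbb N$. For $j\in T_n$ we have $j^{10^6-600}\le\eta_n^{-208}$, so $\mu_j\ge\eta_n^{1/4}$. Therefore
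$$\rho_n\eta_n^{17/2}\le\eta_n^{1/4}\rho_n\eta_n^8\mu_j\le\eta_n^{1/4}a_j\qquad(j\in T_n).\tag{13}$$
We start from $\xi^0=a$. The centre $\xi^{n+1}$ will differ from $\xi^n$ only on $T_n$, and there by at most $\rho_n\eta_n^{17/2}$. By (13), the centres stay positive and the polydiscs are nested.

**Induction hypothesis.** On $(\xi^n,\rho_n,\sigma_n)$ we have a reversible field $X_n=N_n+P_n$ with $\|P_n\|\le\rho_n^{5/4}$. The frequencies $\omega^n$ of $N_n$ are those of $N_0$ plus corrections $h_j$ satisfying
$$\langle j\rangle|h_j|\le\gamma_n,\qquad\langle j\rangle|\partial_lh_j|\le\gamma_n\ \ (l\ne j),\qquad|\partial_lh_l|\le\gamma_nl\qquad(j\ge0,\ l\ge1).\tag{14}$$

Section 4 gives the case $n=0$. We now drop the index $n$, and write $P_k$ for the harmonics of $P$. Put
$$\rho_+=\rho\eta^{10},\qquad \delta=\rho\eta^9,\qquad \Delta=\sigma/4.$$
Given a new centre $\xi'$, split
$$P=P^{\rm av}+P^{\rm res}+P^{\rm nr}.$$
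Here $P^{\rm av}$ is the harmonic $0$, $P^{\rm res}$ collects the $k\ne0$ with $|k\cdot\omega(\xi')|<\delta$, and $P^{\rm nr}$ is the rest. Let $\tilde N$ be the normal form with frequencies $\omega-\omega(\xi')$. Primes on norms refer to $\mathfrak d'=(\xi',e^{2\Delta}\rho_+,\sigma)$.

**Lemma 5 (choice of the centre).** *One can choose $\xi'$ so that*
$$\|P\|'\le C\eta^{-10}\rho^{5/4},\qquad\|P^{\rm res}\|'\le C\eta^{14}\rho^{5/4},\qquad\|\tilde N\|'\le C\rho_+,\tag{15}$$
*and so that $|k\cdot\omega(\xi')|\ge\delta$ for every harmonic $k\ne0$ supported in $T\cap[-n,n]$ with $|k|_\infty\le n$.*

*Proof.* For every allowed $\xi'$, the first bound follows from Lemma 2. The third follows from (14) and the mean value theorem, since $j^2\mu_j\le1$ and $\sum\mu_l<\infty$.

Choose the increments $\xi_j'-\xi_j$, $j\in T$, independently and uniformly in $[-\rho\eta^{17/2},\rho\eta^{17/2}]$. There are three kinds of harmonics $k\ne0$.

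*(a) $\sum_{j\notin T}|k_j|\ge6$.* For $j\notin T$ we have $\xi_j'=a_j\le\rho\eta^8\mu_j$, so $r_j'\le C\eta^4r_j$. By Lemma 2, these harmonics have total norm at most $C\eta^{14}\|P\|$ on $\mathfrak d'$.

*(b) $|k|_1\le4$ and $k$ vanishes on $T$.* Since $\sup_{j\geq1}|\omega_j-j|$ is small, (12) gives $|k\cdot\omega|\ge1$. These harmonics do not occur in $P^{\rm res}$.

*(c) $\sum_{j\notin T}|k_j|\le4$ and $k$ does not vanish on $T$.* Choose $l\in T$ maximizing $l|k_l|$, and call the maximum $K\ge2$. By (14),
$$|\partial_l(k\cdot\omega)-\nu lk_l|\le\gamma K+\gamma\sum_{j\ne l}\frac{|k_j|}j\le\gamma\Big(K+K\sum_j j^{-2}+4\Big)\le5\gamma K.$$
So $|\partial_l(k\cdot\omega)|\ge|\nu|$ for small $\varepsilon$. By Fubini's theorem,
$$\mathbb P\big(|k\cdot\omega(\xi')|<\delta\big)\le C\eta^{1/2}.\tag{16}$$

The norms $|P_k|_*$ on the old domain do not depend on $\xi'$. Therefore
$$\mathbb E\sum_{\substack{k\text{ of kind (c)}\\ |k\cdot\omega(\xi')|<\delta}}|P_k|_*^p\le C\eta^{1/2}\|P\|^p .$$
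By Markov's inequality, with probability at least $2/3$ the resonant harmonics of kind (c) have norm at most
$$(3C\eta^{1/2})^{50}\|P\|\le C'\eta^{25}\|P\|.$$
Restriction to $\mathfrak d'$ costs $\eta^{-10}$. Together with (a) and (b), this gives the second bound in (15).

The last requirement concerns at most $(2n+1)^{2n+1}$ harmonics, all of kind (c). By (16), it fails with probability less than $1/3$, for all $n$, if $\varepsilon$ is small. ∎

**The Newton step.** For each harmonic of $P^{\rm nr}$, put $d_k=ik\cdot\omega(\xi')$ and
$$G_k=\sum_{b=0}^{23}d_k^{-b-1}(-\operatorname{ad}_{\tilde N})^bP_k,\qquad G=\sum_kG_k .$$
The field $G$ is symmetric, because $P$ and $\tilde N$ are reversible and $d_{-k}=\bar d_k=-d_k$. On harmonic $k$ we have $\operatorname{ad}_N=d_k+\operatorname{ad}_{\tilde N}$. Hence
$$\operatorname{ad}_GN=-P^{\rm nr}+P^{\rm err},\qquad P^{\rm err}=\sum_kd_k^{-24}\operatorname{ad}_{\tilde N}^{24}P_k .$$
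Now use (6), (15), $\rho_+/\delta=\eta$ and $\rho^{1/4}=\eta^{50}$. On $\mathfrak d'-\Delta$ we get
$$\|G\|\le C_n\eta^{31}\le\eta^{30},\qquad\|P^{\rm err}\|\le C_n\eta^{14}\rho^{5/4}.\tag{17}$$

Set $N_+=N+P^{\rm av}$ and $P_+=e^{\operatorname{ad}_G}X-N_+$. On $\mathfrak d'-2\Delta=(\xi',\rho_+,\sigma/2)$, formula (9) gives
$$P_+=P^{\rm res}+P^{\rm err}+O(C_n\eta^{21}\rho^{5/4}).$$
Consequently
$$\|P_+\|\le C_n\eta^{14}\rho^{5/4}\le\eta^{25/2}\rho^{5/4}=\rho_+^{5/4}.$$

Finally, $|P^{\rm av}|_*\le\rho^{5/4}$ on the old domain. By the definitions of $|\cdot|$ and $[\,\cdot\,]$, the frequencies of $P^{\rm av}$ satisfy (14) with $\rho^{1/4}$ in place of $\gamma_n$. This closes the induction.

## 6. Proof of Theorem A

**Actions and frequencies.** By (13), $\xi^n$ converges to some $\xi^\infty$ with
$$|\xi_j^\infty/a_j-1|\le C\varepsilon^{1/800},\qquad|\xi_j^\infty-\xi_j^n|\le\rho_n\mu_j/2 .$$
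The frequencies $\omega^n(\xi^\infty)$ converge to some $\omega$, with $\omega_0$ close to $1$. The third bound in (15) and the bounds on $P_i^{\rm av}$, $i\ge n$, give
$$\sup_j|\omega_j-\omega_j^n(\xi^{n+1})|\le C\rho_{n+1}.$$
Fix an even $k\ne0$. For large $n$, Lemma 5 yields
$$|k\cdot\omega|\ge\rho_n\eta_n^9-C|k|_1\rho_n\eta_n^{10}>0.$$
So $(\omega_j)_{j\ge1}$ is rationally independent.

**The invariant torus.** Let $\Phi_n$ be the time-one flow of the generator $G_n$ of step $n$. Put $\Psi_n=\Phi_{-1}\circ\dots\circ\Phi_{n-1}$, and write
$$w_j\circ\Psi_n=W_j^n,\qquad t\circ\Psi_n=t+\beta^n .$$
By (10) and (17), for each fixed $j$ the norms of $W_j^n$ and $\beta^n$ on the $n$-th domain are bounded, and their increments are summable. Evaluate them at $w_l=\sqrt{\xi_l^\infty}\,e^{i\theta_l}$. They converge uniformly to continuous functions $W_j(\theta)$ and $\beta(\theta)$ on $\mathbb T^{\mathbb N}$. By (11),
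$$\big|W_j(\theta)-\sqrt{\xi_j^\infty}\,e^{i\theta_j}\big|\le C\eta_0^{30}\sqrt{a_j},\tag{18}$$
and the same bound holds for $W_j^n$.

By (11) again, $X_nW_j^n=(Xw_j)\circ\Psi_n$. By (5), $P_nW_j^n\to0$ uniformly on the torus. Thus, along the rotation $\theta+\omega^n(\xi^\infty)\tau$,
$$\frac d{d\tau}W_j^n=(Xw_j)(W^n)+o(1).$$
The analogous equation holds for $t+\beta^n$. Each component of $X$ is continuous on the compact set $\{|w_l|^2\le2a_l\ \forall l\}$, so we may integrate in $\tau$ and pass to the limit. It follows that
$$w=W(\theta+\omega\tau),\qquad t=\omega_0\tau+\beta(\theta+\omega\tau)-\beta(\theta)\tag{19}$$
solves (3).

Lemma 1 now gives a continuous map $z(\theta)$ such that $z(\theta+\omega\tau)$ solves (1). Since $|c_j|\le C\varepsilon$ on the torus, $z_j$ also satisfies (18).

**Injectivity.** Suppose $z(\theta)=z(\theta')$. The nonlinearity of (1) is Lipschitz near $0$ for the norm $(\sum j^2|z_j|^2)^{1/2}$, so solutions are unique. The rotation has dense orbits. Hence $z(\phi+\theta'-\theta)=z(\phi)$ for all $\phi$. By (18), the Fourier coefficient of $z_j$ at $e^{i\phi_j}$ is nonzero. Therefore $\theta_j'=\theta_j$ for all $j$.

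**Return to physical time.** Put $\Omega_j=\omega_j/\omega_0$ and $\psi(\theta)=\theta+\Omega\beta(\theta)$. With $t(\tau)$ as in (19),
$$\psi(\theta+\omega\tau)=\psi(\theta)+\Omega\,t(\tau).$$
Since $\dot t$ is close to $1$, the map $\tau\mapsto t$ is a bijection of $\mathbb R$. So $\psi$ maps each orbit of the rotation bijectively onto itself. Being continuous, $\psi$ is a homeomorphism of $\mathbb T^{\mathbb N}$.

Let $\mathcal U$ be $z\circ\psi^{-1}$ followed by the injection $z\mapsto(u,u_t)$ of Section 2.1. This proves assertion 1; the solutions are classical because of the decay of $a_j$. By (2),
$$jq_j-i\,dq_j/dt=z_j+O(\varepsilon|z_j|),$$
so assertion 2 follows from (18). ∎

## 7. Proof of Theorem B

### 7.1. Preparation

We use series in $w_l^\pm$, $l\in\mathbb Z$. Their coefficients are bounded holomorphic functions of $V$ on $\|V\|_\infty<2$, real for real $V$. The norm is that of Section 2.2, with $L=\sum(w_l+\bar w_l)$ and domination uniform in $V$. A bar exchanges $w$ and $\bar w$.

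A monomial $w_{l_1}^{s_1}\cdots w_{l_d}^{s_d}$ has momentum $j=\sum s_il_i$. We assign to it the harmonic $k=\sum s_ie_{l_i}-e_j$. Let $F_j$ denote the part of a series $F$ with momentum $j$.

We seek series $c,B$ of order at least three such that $u_j=w_j+c_j$ maps solutions of
$$\dot w_j=i(j^2+V_j)w_j+iB_j\tag{20}$$
to solutions of (S). With $v=\sum w_l+c$, this amounts to
$$B+\Lambda c=F:=f(v\bar v)v-\sum_l\big(B_l\partial_{w_l}-\overline{B_l}\,\partial_{\bar w_l}\big)c,$$
where $\Lambda$ now multiplies a monomial by $\sum k_l(l^2+V_l)$.

Let $\Pi$ keep the monomials with $|\sum k_ll^2|\ge4d$. On them, $|\Lambda|\ge4d-2(d+1)\ge d$. We solve
$$c=\Lambda^{-1}\Pi F,\qquad B=(1-\Pi)F.$$
Let $\hat c$ be $c$ with each monomial multiplied by its degree. The norm of the sum in $F$ is at most $2/R$ times the product of the norms of $B$ and $\hat c$. For $(B,\hat c)$ in a ball of radius $CR^3$, the term $f(v\bar v)v$ is $O(R^3)$, with Lipschitz constant $O(R^2)$. So the equations define a contraction for small $R$. By induction on the degree, each coefficient depends on finitely many $V_l$.

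### 7.2. Norms

We use Section 3 with the following changes:

* indices run over $\mathbb Z$, harmonics need not be even, and there is no variable $t$;
* $\xi_j=\mu_j=a_j$ and $\rho\le1$;
* coefficients also depend on $V$ in a polydisc $\|V-V^n\|_\infty<\rho$, and all fields annihilate $V$;
* $\chi(k)=\max\{\langle j\rangle^2:k_j\ne0\}$;
* the factor $j$ in $|X|_j$ and the seminorm $[X]$ are omitted.

Lemma 3 still holds, since only (5) and (7) are now needed. In Section 3, evenness was used only in Lemma 2 and in the first part of (11). Since now $a_j\le r_j^2\le2e^2a_j$, these are replaced by
$$|X|_*'\le C(\rho/\rho')|X|_*,\qquad|\Phi_j(w)-w_j|\le C\|G\|\sqrt{a_j}.\tag{21}$$

### 7.3. The initial estimate

Let $P$ be the nonlinear part of (20). Expand it over ordered monomials. At the cost of a factor $d$, assume that $|l_1|$ is the largest index. Put $H=\prod_{i\ge2}\langle l_i\rangle$. Since $\langle j\rangle\le d\langle l_1\rangle$, each term has norm
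$$|\cdot|\le\rho^{-1}(C\sqrt\varepsilon)^{d-1}H^{-M/2}.$$

Fix the signs and $l_2,\dots,l_d$. Then $j$ determines $l_1$. There are two cases.

* If $s_1=+$ and $\sum_{i\ge2}s_il_i=0$, then $l_1=j$. All $j$ give the same harmonic, with $\chi(k)\le H^2$, and the norm is a supremum over $j$.
* Otherwise, $\Pi B=0$ gives $|j^2-s_1l_1^2|\le5dH^2$. When $s_1=+$ we also have $1\le|j-l_1|\le dH$. For either sign, $|j|,|l_1|\le5dH^2$. So there are at most $CdH^2$ harmonics, each with $\chi(k)\le Cd^2H^4$.

For $M\ge400$ we have $2+p(4-M/2)<-1$. Summing $p$-th powers over the indices and over $d\ge3$ gives $\|P\|\le C\varepsilon/\rho$. With $\rho_0=\varepsilon^{1/3}$, this is at most $\rho_0^{5/4}$.

The same bound on monomials, summed without $p$-th powers, gives $|c_j|\le C\varepsilon\sqrt{a_j}$ whenever $|w_l|^2\le2a_l$ for all $l$.

### 7.4. Iteration and limit

Put $\rho_n=\rho_0^{(21/20)^n}$, and define $\eta_n,\sigma_n,\gamma_n$ as before. The frequencies are $\omega_j=j^2+V_j+h_j(I,V)$. In place of (14), we assume that $h$ is $C\gamma_n$-Lipschitz into $\ell^\infty$ for the norm $\max(\sup|I_j|/a_j,\|V\|_\infty)$.

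We now move the centre of $V$ instead of $\xi$. Choose $y$ with independent coordinates, uniform in $[-\rho\eta^8,\rho\eta^8]$. By the contraction principle there is a real $V^{n+1}$ with
$$\omega(a,V^{n+1})=\omega(a,V^n)+y,\qquad\|V^{n+1}-V^n\|_\infty\le2\rho\eta^8 .$$
For every $k\ne0$, the probability that $|k\cdot\omega(a,V^{n+1})|<\delta$ is at most $\eta$. So (16) holds for all nonzero harmonics.

The Markov argument of Lemma 5, together with (21) and the Lipschitz bound on $h$, now gives all the conclusions of that lemma, with $T=\mathbb Z$. The estimates of $G$ and $P_+$ in the Newton step used only (6), (9) and (15), so they are unchanged. The frequencies of $P^{\rm av}$ are bounded by $\rho^{5/4}$. By Cauchy's inequality they are $C\rho^{1/4}$-Lipschitz on the next polydisc. This closes the induction.

The centres converge to a real $V$ with $\|V-V^0\|_\infty\le\rho_0$. Evaluate all objects at this $V$. The first three parts of Section 6 apply with $\xi^\infty=a$ and $\Phi_{-1}=\mathrm{id}$, using (21) and uniqueness for (S) in $H^1$. They give rational independence, an injective invariant torus, and (18) for $u_j=w_j+c_j$. Since $\eta_0^{30}=\varepsilon^{1/20}$, Theorem B follows. ∎
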